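# Energy cascades and instability of the flat surface for gravity–capillary water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rest state of the full irrotational gravity–capillary water wave system in deep water is unstable in every Sobolev norm above the energy, for both two- and three-dimensional fluids. Arbitrarily small data with bounded spectrum can transfer a fixed fraction of their energy to arbitrarily high frequencies. High derivatives of the surface can become pointwise large in polynomial time, even for data that are small in weakly weighted spaces. Generic Sobolev data have no bounded global solution. For two-dimensional fluids, the stability time of very smooth data of size $\varepsilon$ is $\varepsilon^{-2}$, up to arbitrarily small powers of $\varepsilon$.

## 1. Introduction

Consider an irrotational ideal fluid of infinite depth below the graph of $\eta(t,x)$, where $x\in\mathbb R^d$ and $d\in\{1,2\}$. Let $\psi$ be the trace of the velocity potential and $G(\eta)$ the Dirichlet–Neumann operator. When gravity and surface tension are both positive, scaling makes both equal to $1$. The equations are then

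$$
\partial_t\eta=G(\eta)\psi,\qquad 
\partial_t\psi=-\eta+\operatorname{div}\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}-\frac{|\nabla\psi|^2}{2}+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)} .\tag{1}
$$

This is a canonical Hamiltonian system [Za], with energy

$$
\mathcal H=\int \tfrac12\psi\, G(\eta)\psi+\tfrac12\eta^2+\big(\sqrt{1+|\nabla\eta|^2}-1\big)\,dx .
$$

Put

$$
u=\langle D\rangle\eta+i|D|^{1/2}\psi,\qquad \Lambda(\xi)=\sqrt{|\xi|+|\xi|^3},\qquad \mathcal X^s=H^{s+1/2}\times H^s .
$$

The quadratic part of $\mathcal H$ is $\frac12\|u\|_2^2$, and the linearized equation is $\partial_tu+i\Lambda u=0$. A solution is *smooth* if $(\eta,\psi)$ is continuous in time with values in $H^\infty$. The *spectrum* of a function is the support of its Fourier transform.

### Previous results

The small data theory asks whether the flat surface is stable for all time.

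**Localized data.** For $d=1$, global regularity is known for pure gravity waves [IP1, AD]. It is also known for pure capillary waves, by Ionescu–Pusateri [IP2, IP3] and Ifrim–Tataru [IT]. For $d=2$ it is known for gravity waves [GMS1, W], capillary waves [GMS2], and for (1), by Deng–Ionescu–Pausader–Pusateri [DIPP]. In these theorems the high Sobolev norms grow at most like a small power of $t$.

**Weakly localized or non-localized data.** For gravity waves with $d=2$, Zheng [Zh] proved global existence with any weight $\langle x\rangle^\beta$, $\beta>0$. Ifrim–Pineau–Tataru [IPT] recently removed the weight and obtained uniform Sobolev bounds. For periodic gravity–capillary waves, lifespans of order $\varepsilon^{-2}$ are proved in [BFF, FMM].

**Growth.** Transfer of energy to high frequencies was proved for the cubic Schrödinger equation on $\mathbb T^2$ in [CKSTT], and with polynomial time bounds in [GK]. For water waves, Langella–Maspero–Murgante–Terracina [LMMT] obtained Sobolev growth for periodic gravity waves with nonzero constant vorticity. Small scale creation with vorticity is studied in [Tu]. To our knowledge, no cascade from small smooth data was known for irrotational water waves.

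### Results

**Theorem 1 (energy cascade).** There is an absolute constant $c_0>0$ with the following property. Let $d\in\{1,2\}$, $\varepsilon\in(0,1]$ and $N\in\mathbb N$. Then (1) has a smooth solution on some interval $[0,T]$, with Schwartz data, such that

$$
\operatorname{supp}\hat u(0)\subset\{c_0/N\le|\xi|\le3\},\qquad \|u(0)\|_2=\varepsilon,\qquad \|\mathbf 1_{|D|\ge N}\,u(T)\|_2\ge c_0\varepsilon .
$$

In particular, for every $s>0$ and $K>1$ there is a smooth solution with $\|u(0)\|_{H^s}\le 1/K$ and $\|u(T)\|_{H^s}\ge K$.

**Theorem 2 (pointwise growth in polynomial time).** Let $\beta_1=\frac12$ and $\beta_2=\frac14$. For every $\theta>0$ there is $c_\theta>0$ such that the following holds for all large $T$. There is a smooth solution on $[0,T]$, with Schwartz data whose spectrum lies in $\{|\xi|\le3\}$, such that

$$
\|\langle x\rangle^\beta(\eta,\psi)(0)\|_2\le T^{\beta-\beta_d+\theta}\quad(0\le\beta\le1),
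$$

$$
\|\partial_{x_1}^m\eta(T)\|_{L^\infty}\ge C_m^{-1}\,T^{c_\theta m-2}\quad(m\in\mathbb N).
$$

**Theorem 3 (the stability time).** Let $d=1$, $0<\theta<1$ and $s\in\{3,\frac92,6,\dots\}$. Let $\varepsilon$ be sufficiently small, depending on $s$ and $\theta$.

1. All smooth data with $\|u(0)\|_{H^s}\le\varepsilon$ give smooth solutions with $\|u(t)\|_{H^s}\le C_s\varepsilon$ for $0\le t\le\varepsilon^{-2+\theta}$.
2. If $s\ge s_0(\theta)$, some such data give a smooth solution with $\|u(t)\|_{H^s}\ge1/\varepsilon$ at $t=\varepsilon^{-2-\theta}$.

**Theorem 4 (generic unboundedness).** Let $d\in\{1,2\}$ and $s>2+d/2$. Let $\mathcal Y$ be either $\mathcal X^s$ or its subspace of data with spectrum in $\{|\xi|\le3\}$. For all data in a dense $G_\delta$ subset of $\mathcal Y$, either the $\mathcal X^s$ solution has finite lifespan, or

$$
\limsup_{t\to\infty}\ t^{-\varrho}\,\|(\eta,\psi)(t)\|_{\mathcal X^s}=\infty .
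$$

One can always take $\varrho=0$. For $s\ge s_1$ one can take $\varrho=c_1s$, where $c_1,s_1>0$ are absolute constants.

Thus the uniform Sobolev bounds known for small gravity waves with $d=2$ fail as soon as any surface tension is present.

We do not decide which alternative occurs in Theorem 4. Our data are not small in the strongly weighted norms of [IP3, DIPP], and we do not settle global regularity of (1) with $d=1$ for such data.

### Method

A capillary wave of large wavenumber $k$ resonates with a gravity wave of wavenumber about $4/(9k)$. Iterating gives an infinite ladder of resonant triads. We store energy in the long waves of the ladder, which then drive a short wave upward. Theorem 1 rests on a virial inequality for this chain. To pass to the full equations we use an energy inequality whose cubic term gains half a derivative.

Several ingredients have precedents.

- Resonant triads go back to [McG], and the single-triad approximation was justified in [SW]. Resonant chains for $\Lambda$ also appear in the study of the kinetic equation in [DIP].
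- Commuting with time derivatives is a known device for capillary waves [RT]. A related gain of derivatives is used in [DIPP].
- The explicit chain in Section 7 is the perfect state transfer chain of [CDEL].
- Section 8 combines frequency-dependent time intervals [IKT] with Young integration [CG].
- The Baire argument follows Hani [H].

## 2. The Hamiltonian

We write $f(x)=\int e^{ix\cdot\xi}\hat f(\xi)\,d\xi$ and $\langle f,g\rangle=\operatorname{Re}\int f\bar g$. We use the Wiener norms

$$\|f\|_{A^m}=\|\langle\xi\rangle^m\hat f\|_{L^1},\qquad A=A^0.$$

We need two facts from the local theory.

**(L1)** [ABZ, Theorem 1.1 and §2.2] For $s>2+d/2$, every datum in $\mathcal X^s$ has a unique local solution in $C([0,T];\mathcal X^s)$. Moreover $\|G(\eta)\psi\|_{H^{s-1}}\le C(\|\eta\|_{H^{s+1/2}})\|\psi\|_{H^s}$.

**(L2)** [PN, Theorem 1.2] In infinite depth this solution continues as long as $\eta$ stays bounded in $C^3$ and $\nabla\psi$ stays bounded in $C^1$. In particular, a smooth solution continues smoothly as long as $\|u\|_{A^2}$ stays bounded.

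Let $u^+=u$ and $u^-=\bar u$. A *form* of degree $n$ with symbol $(m_\sigma)$ is an expression

$$
\sum_{\sigma\in\{\pm\}^n}\int_{\xi_1+\dots+\xi_n=0}m_\sigma(\xi_1,\dots,\xi_n)\prod_i\widehat{u^{\sigma_i}}(\xi_i).
$$

A *map* of degree $n$ is defined in the same way: its Fourier transform at $\xi$ is the integral over $\sum\xi_i=\xi$. By Young's inequality, a form with bounded symbol is bounded on $L^2\times L^2\times A\times\dots\times A$.

**Lemma 5.** If $\|u\|_A$ is small, then $\mathcal H=\frac12\|u\|_2^2+\sum_{n\ge3}\mathcal H_n(u)$, where $\mathcal H_n$ is a form of degree $n$ with symbol bounded by $C^n$. The cubic term is

$$
\mathcal H_3=(2\pi)^d\operatorname{Re}\iint \hat u(\xi)\hat u(\zeta)\Big[h(\xi,\zeta)\overline{\hat u(\xi+\zeta)}+h_0(\xi,\zeta)\hat u(-\xi-\zeta)\Big]d\xi\, d\zeta ,
$$

with $h$ and $h_0$ real and symmetric. If $r$ and $R$ are the smallest and largest of $|\xi|,|\zeta|,|\xi+\zeta|$, then

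$$
|h|+|h_0|\lesssim (r/\langle R\rangle)^{1/2}.\tag{2}
$$

For $k,p>0$ one has $h(ke_1,pe_1)=\sqrt{kp}\,/(4\langle k+p\rangle)$.

*Proof.* Flatten the fluid domain by a vertical translation. Dirichlet's principle gives

$$
\int\psi G(\eta)\psi=\min_{\phi|_{z=0}=\psi}\big\langle(I+\mathsf M)\nabla_{x,z}\phi,\nabla_{x,z}\phi\big\rangle_{L^2(z<0)},\qquad 
\mathsf M=\begin{pmatrix}0&-\nabla\eta\\-\nabla\eta^{T}&|\nabla\eta|^2\end{pmatrix}.
$$

Let $\phi_0=e^{z|D|}\psi$ and $F=\nabla_{x,z}\phi_0$. Let $\Pi$ be the orthogonal projection onto the closure of $\nabla_{x,z}C_c^\infty(z<0)$, so that $\Pi F=0$. The minimizing gradient is $(I+\Pi\mathsf M)^{-1}F$. The minimum is therefore

$$
\|F\|^2+\sum_{l\ge0}\langle\mathsf M(-\Pi\mathsf M)^lF,F\rangle .
$$

Since $\Pi$ commutes with horizontal translations, it is a Fourier multiplier in $x$ whose values are orthogonal projections in $L^2_z$. Also $\hat F(\xi,\cdot)$ equals $|\xi|^{1/2}\hat\psi(\xi)$ times a unit vector of $L^2_z$. Finally, $\nabla\eta$ and $|D|^{1/2}\psi$ are obtained from $u^\pm$ by bounded multipliers. Each term of degree $n$ thus has symbol at most $C^n$, and there are at most $2^n$ such terms. The area term is a power series in $\nabla\eta$ and obeys the same bound.

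Integrating by parts and using $\Delta_{x,z}\phi_0=0$, we find

$$
\mathcal H_3=-\iint\nabla\eta\cdot\nabla\phi_0\,\partial_z\phi_0=\tfrac12\int\eta\big(|\nabla\psi|^2-(|D|\psi)^2\big).
$$

Put

$$\ell(\xi,\zeta)=\frac{\xi\cdot\zeta+|\xi||\zeta|}{\langle\xi+\zeta\rangle\sqrt{|\xi||\zeta|}}.$$

Substituting $\eta=\langle D\rangle^{-1}\operatorname{Re}u$ and $\psi=|D|^{-1/2}\operatorname{Im}u$ gives

$$
8h=\ell(\xi,\zeta)-\ell(\xi,-\xi-\zeta)-\ell(\zeta,-\xi-\zeta),
$$

and $24h_0$ is the same sum with all signs positive. This yields the formula for $h(ke_1,pe_1)$.

We have $0\le\xi\cdot\zeta+|\xi||\zeta|\le\min(2|\xi||\zeta|,\frac12|\xi+\zeta|^2)$. If $r=|\xi+\zeta|$, then $\ell\lesssim r^2/(\langle r\rangle R)\le r/\langle R\rangle$. Otherwise $\ell\lesssim\sqrt{rR}/\langle R\rangle$. This proves (2). ∎

In the variable $u$, Hamilton's equations read

$$
\partial_tu=-i\Lambda\nabla\mathcal H(u),\qquad \nabla\mathcal H(u)=u+\sum_{n\ge2}\mathcal N_n(u).\tag{3}
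$$

Here $\mathcal N_n$ is a map of degree $n$ with symbol at most $C^n$, and

$$
\widehat{\mathcal N_2(u)}(\xi)=\int\Big[h(\xi-\zeta,\zeta)\hat u(\xi-\zeta)\hat u(\zeta)+2h(\xi,\zeta)\hat u(\xi+\zeta)\overline{\hat u(\zeta)}+3h_0(\xi,\zeta)\overline{\hat u(\zeta)\hat u(-\xi-\zeta)}\Big]d\zeta.\tag{4}
$$

The Hessian $\mathcal H''(u)$ is a symmetric real-linear operator on $L^2$, and $\|\mathcal H''(u)-I\|\lesssim\|u\|_A$.

## 3. An energy inequality with a gain

For a form or a map, let $\mu_1\ge\mu_2\ge\dots$ be the numbers $\langle\xi_i\rangle$ in decreasing order.

**Proposition 6.** Let $s=3k/2$, with $k\ge2$ an integer. Let $u$ be a smooth solution with $\|u\|_A$ sufficiently small, depending on $s$. Then

$$
\mathcal E=2\mathcal H(u)+\langle\mathcal H''(u)\partial_t^ku,\partial_t^ku\rangle
$$

is comparable to $\|u\|_{H^s}^2$, and

$$
\mathcal E'=\mathcal C(u)+O\big(\|u\|_{A^2}^2\|u\|_{H^s}^2\big),\tag{5}
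$$

where $\mathcal C$ is a cubic form with symbol $O(\mu_1^{2s-1/2}\mu_3^2)$. If $\int_0^t\|u\|_{A^2}^2\le1$, then

$$
\|u(t)\|_{H^s}\lesssim_s\|u(0)\|_{H^s}+\|u(0)\|_2\Big(\int_0^t\|u\|_{A^2}\Big)^{2s}.\tag{6}
$$

*Proof.* Constants in this proof depend on $s$. Write $u_j=\partial_t^ju$.

We claim that $u_j$ equals $(-i\Lambda)^ju$ plus a series of maps of degrees $m\ge2$ with symbols at most $C^m\mu_1^{3j/2}$. This follows by induction from $u_{j+1}=-i\Lambda\partial_t^j\nabla\mathcal H(u)$. Indeed, $\partial_t^j\mathcal N_n(u)$ is a sum of $n^j$ multilinear terms $\mathcal N_n(u_{j_1},\dots,u_{j_n})$ with $\sum j_i=j$. Substituting the series produces at most $C^m$ terms of degree $m$, and the outer $\Lambda$ costs at most $(m\mu_1)^{3/2}$.

Consequently $\|u_k-(-i\Lambda)^ku\|_2\lesssim\|u\|_A\|u\|_{H^s}$, which gives $\mathcal E\asymp\|u\|_{H^s}^2$.

Next, $\partial_tu_k=-i\Lambda(\mathcal H''(u)u_k+R_k)$. Here $R_k$ collects the terms $\mathcal N_n(u_{j_1},\dots,u_{j_n})$ with $\sum j_i=k$ in which at least two of the $j_i$ are positive. Since $\mathcal H$ is conserved and $i\Lambda$ is skew,

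$$
\mathcal E'=\mathcal H'''(u)[u_1,u_k,u_k]+2\langle\mathcal H''(u)u_k,-i\Lambda R_k\rangle .
$$

Expand each $u_j$ in powers of $u$. In a resulting form, each factor $u_j$ occupies its own block of frequencies. It costs the largest $\langle\xi_i\rangle$ of that block to the power $3j/2$. The total power, including the explicit $\Lambda$, is $2s+\frac32$. At least three blocks have $j\ge1$, so one of them contains neither of the two largest frequencies. The symbol of degree $m$ is therefore at most $C^m\mu_1^{2s}\mu_3^{3/2}$.

Since $\mu_1\le m\mu_2$, the terms with $m\ge4$ sum to the error in (5). The cubic terms contain the symbol of $\mathcal H_3$, and (2) supplies the extra factor $(\mu_3/\mu_1)^{1/2}$. This proves (5).

In particular $|\mathcal C(u)|\lesssim\|u\|_{A^2}\|u\|^2_{H^{s-1/4}}$. Conservation of $\mathcal H$ gives $\|u\|_2\asymp\|u(0)\|_2$. By interpolation, $y=\mathcal E/\|u(0)\|_2^2$ satisfies

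$$
y'\lesssim\|u\|_{A^2}\,y^{1-1/(4s)}+\|u\|_{A^2}^2\,y .
$$

Gronwall's inequality for $y^{1/(4s)}$ gives (6). ∎

## 4. The resonant ladder

Let $\Phi(\xi,\zeta)=\Lambda(\xi+\zeta)-\Lambda(\xi)-\Lambda(\zeta)$. For positive scalars $x,y$ put $P=xy$ and $S=x+y$. From $\Lambda(S)^2-\Lambda(x)^2-\Lambda(y)^2=3PS$ we obtain

$$
\Phi(x,y)=\frac{2\Lambda(x)\Lambda(y)(\Psi-1)}{\Lambda(S)+\Lambda(x)+\Lambda(y)},\qquad 
\Psi=\frac{3PS}{2\Lambda(x)\Lambda(y)}=\frac{3\sqrt P\,S}{2\sqrt{(1-P)^2+S^2}} .
$$

Since $S^2\ge4P$, it follows that

$$
|\Phi|\asymp\min(\Lambda(x),\Lambda(y))\,|\Psi-1|,\qquad \frac{3P}{1+P}\le\Psi\le\frac32\sqrt P.\tag{7}
$$

Hence for each $x$ there is $y$ with $\Phi(x,y)=0$ and $\frac49\le xy\le\frac12$. Define the ladder recursively by

$$
k_0=2,\qquad \Phi(k_j,p_j)=0,\qquad \tfrac49\le k_jp_j\le\tfrac12,\qquad k_{j+1}=k_j+p_j .
$$

Then $p_j\le\frac14$ and $\frac89\le k_{j+1}^2-k_j^2\le\frac{17}{16}$. Therefore

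$$\tfrac89(j+1)\le k_j^2\le4(j+1).$$

For $x\ge1$ we have $\Lambda''(x)=(3x^4+6x^2-1)/(4\Lambda^3)\gtrsim x^{-1/2}$. Thus

$$
\partial_x\Phi(x,p_j)\gtrsim p_jx^{-1/2}\qquad(x\ge1).\tag{8}
$$

In particular the $p_j$ are distinct.

Define the couplings by $\gamma_{-1}=0$ and

$$\gamma_j=2h(k_je_1,p_je_1)\sqrt{\Lambda(k_j)\Lambda(p_j)\Lambda(k_{j+1})}.$$

With $P=k_jp_j$ and $S=k_{j+1}$, the relation $\Psi=1$ gives $\gamma_j^2=\frac38P^2S^{3/2}/\langle S\rangle$ and $P=\frac49+O(S^{-2})$. So $\gamma_j^2=\frac2{27}k_j^{1/2}+O(k_j^{-3/2})$. For an absolute constant $C_0$ we conclude that

$$
\gamma_j^2\asymp(j+1)^{1/4},\qquad|\gamma_j^2-\gamma_{j-1}^2|\le C_0(j+1)^{-3/4}\qquad(j\ge0).\tag{9}
$$

For $J\ge1$ let $\Sigma=\{k_0,\dots,k_J,p_0,\dots,p_{J-1}\}$. Define a symmetric real-bilinear map $\Gamma$ on $\mathbb C^\Sigma$ by

$$
\Gamma(\mathbf b,\mathbf b)_{k_j}=-i\gamma_{j-1}b_{k_{j-1}}b_{p_{j-1}}-i\gamma_jb_{k_{j+1}}\overline{b_{p_j}},\qquad 
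\Gamma(\mathbf b,\mathbf b)_{p_j}=-i\gamma_jb_{k_{j+1}}\overline{b_{k_j}} .
$$

Terms with indices outside $\Sigma$ are omitted. For $b_{k_j}=r_j$ and $b_{p_j}=iq_j$ with $r_j,q_j$ real, the equation $\dot{\mathbf b}=\Gamma(\mathbf b,\mathbf b)$ becomes

$$
\dot r_j=\omega_{j-1}r_{j-1}-\omega_jr_{j+1},\qquad \dot q_j=-\gamma_jr_jr_{j+1},\tag{10}
$$

where $\omega_j=\gamma_jq_j$ and $\omega_{-1}=\omega_J=0$.

**Lemma 7.** There is an absolute constant $c>0$ such that, for each $J\ge100$, the equation $\dot{\mathbf b}=\Gamma(\mathbf b,\mathbf b)$ has a nonzero solution on $[0,1]$ with $b_{k_j}(0)=0$ for $j\ge1$ and

$$
\sum_{j+1>(J+1)/40}\Lambda(k_j)|b_{k_j}(1)|^2\ge c\sum_{\kappa\in\Sigma}\Lambda(\kappa)|b_\kappa(0)|^2 .
$$

*Proof.* For $-1\le j\le J$ set

$$
\lambda_j=8C_0\big[(j+1)^{1/4}-(j+1)(J+1)^{-3/4}\big]\ge0 .
$$

Note that $\lambda_{-1}=\lambda_J=0$. Solve (10) with $r_j(0)=\delta_{j0}$ and $\omega_j(0)=\sqrt{\lambda_j}$. By (9), $q_j(0)\lesssim1$. Hence

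$$
\sum_\kappa\Lambda(\kappa)|b_\kappa(0)|^2\lesssim\Lambda(k_0)+\sum_{j<J}\Lambda(p_j)=\Lambda(k_J).\tag{11}
$$

Put $n_j=\sum_{l>j}r_l^2$. The quantities $\sum r_j^2=1$ and $q_j^2+n_j$ are conserved. So the solution is global and bounded, and $\omega_j^2=\lambda_j-\gamma_j^2n_j$ for $-1\le j\le J$.

Let $Z=\sum(j+1)r_j^2$. Then $\dot Z=2\sum\omega_jr_jr_{j+1}$, which is bounded. When we differentiate again, the terms $r_jr_{j+2}$ cancel, leaving

$$
\tfrac12\ddot Z=\sum_{j=0}^J(\omega_j^2-\omega_{j-1}^2)r_j^2-\sum_{j=0}^{J-1}\gamma_j^2r_j^2r_{j+1}^2 .
$$

In the first sum,

$$\omega_j^2-\omega_{j-1}^2=\lambda_j-\lambda_{j-1}-(\gamma_j^2-\gamma_{j-1}^2)n_j+\gamma_{j-1}^2r_j^2.$$

The second sum is at most $\frac12\sum_{j=0}^J(\gamma_j^2+\gamma_{j-1}^2)r_j^4$. Using $n_j+r_j^2\le1$, (9) and Jensen's inequality, we get

$$
\begin{aligned}
\tfrac12\ddot Z&\ge\sum_j\Big[\lambda_j-\lambda_{j-1}-(\gamma_j^2-\gamma_{j-1}^2)\big(n_j+\tfrac12r_j^2\big)\Big]r_j^2\\
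&\ge C_0\sum_j\big[(j+1)^{-3/4}-8(J+1)^{-3/4}\big]r_j^2\\
&\ge C_0\big[Z^{-3/4}-8(J+1)^{-3/4}\big].
\end{aligned}
$$

Suppose $Z\le(J+1)/20$ for all time. Since $20^{3/4}>8$, the function $\ddot Z$ would be bounded below by a positive constant. This contradicts the boundedness of $\dot Z$.

So $Z(\tau_*)>(J+1)/20$ for some $\tau_*>0$. At that time $\sum_{j+1>(J+1)/40}r_j^2\ge\frac1{40}$, and $\Lambda(k_j)\gtrsim\Lambda(k_J)$ for these $j$. In view of (11), the rescaled solution $\tau_*\mathbf b(\tau_*\tau)$ has the required properties. ∎

## 5. Reduction to the resonant equation

### Parameters

Fix $0<\delta\le1/50$. Let $M$ be large, and let

$$
a=M^{-\nu},\qquad J\le M^{1/10}.
$$

We write $F\preceq F'$ if $F\le M^CF'$ for all sufficiently large $M$, with $C$ an absolute constant. The threshold for $M$ may depend on the fixed parameters, including $\nu$, but $C$ may not. Only finitely many such $C$ occur. We fix $\nu=\nu(\delta)$ so large that always $M^C\le a^{-\delta/10}$.

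Write $\xi=(\xi^\parallel,\xi^\perp)$, with $\xi^\perp=0$ when $d=1$. Let

$$
W(\xi)=1+(a^{-3/5}\xi^\perp)^2,\qquad \|f\|_{L^2_W}=\|W(D)f\|_2 .
$$

Since $W(\xi_1+\dots+\xi_n)\le n^2\max W(\xi_i)$, multilinear maps can be estimated in $L^2_W$ with one factor in $L^2_W$ and the others in $A$.

### The resonant nonlinearity

Define

$$
\mathcal R=\big\{(\xi,\zeta):\ |\xi|,|\zeta|,|\xi+\zeta|\le M,\quad|\Phi(\xi,\zeta)|<M^{-1}\min(\Lambda(\xi),\Lambda(\zeta))\big\}.
$$

On $\mathcal R$ we have

$$
0.9\,\Lambda(\zeta)<\Lambda(\xi+\zeta)-\Lambda(\xi)<2\Lambda(\zeta),\tag{12}
$$

$$
|\xi+\zeta|>\max\big(|\xi|,|\zeta|,\tfrac35\big),\qquad \min(|\xi|,|\zeta|)\gtrsim1/M.\tag{13}
$$

Inequality (12) is immediate, and with its symmetric version it gives $|\xi+\zeta|>\max(|\xi|,|\zeta|)$. For the rest of (13), assume $x=|\xi|\ge|\zeta|$. Put $S=|\xi+\zeta|$ and $y=S-x\le|\zeta|$. If $S\le\frac35$, then

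$$
\Lambda(S)-\Lambda(x)=\frac{y(1+S^2+Sx+x^2)}{\Lambda(S)+\Lambda(x)}\le\frac{2.08\,y}{(1+\sqrt2)\sqrt y}<0.9\,\Lambda(\zeta),
$$

contrary to (12). So $S>\frac35$ and $x\ge\frac3{10}$. Now (12) and the mean value theorem give $|\zeta|^{1/2}\lesssim M^{1/2}|\zeta|$, which completes the proof of (13).

Let $h_{\mathcal R}=h\mathbf 1_{\mathcal R}$. Let $Q(z,z)$ be $-i\Lambda\mathcal N_2(z)$ with $h$ replaced by $h_{\mathcal R}$ and $h_0$ replaced by $0$. Its symmetric polarization is

$$
2Q(v,w)=-i\Lambda(S_vw+S_v^*w+K_vw),
$$

where

$$
\widehat{S_vw}(\xi)=2\!\int\! h_{\mathcal R}(\xi-\zeta,\zeta)\hat w(\xi-\zeta)\hat v(\zeta)\,d\zeta,\qquad 
\widehat{K_vw}(\xi)=2\!\int\! h_{\mathcal R}(\xi,\zeta)\hat v(\xi+\zeta)\overline{\hat w(\zeta)}\,d\zeta .
$$

For any real Fourier multiplier $m$,

$$
\langle mw,-i\Lambda(S_v+S_v^*)w\rangle=\operatorname{Im}\int\big([m\Lambda,S_v]w\big)\,\bar w\,dx.\tag{14}
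$$

**Proposition 8.** Let $u$ be a smooth solution on $[0,T']$, with $T'\le1/a$. Suppose that $u(0)$ has spectrum in $\{|\xi|\le3\}$, that $\|u(0)\|_2\le1$, and that

$$
\sup_{[0,T']}\|u\|_{A^2}\le aM^{1/4}.\tag{B}
$$

Then there is $z(t)$ with spectrum in $\{|\xi|\le M\}$ such that $\|u-z\|_{A^2}\preceq a^2$ and, for $X\in\{A,L^2,L^2_W\}$,

$$
\|u-z\|_X\preceq a\|z\|_X+a^5,\qquad \|(\partial_t+i\Lambda)z-Q(z,z)\|_X\preceq a^2\|z\|_X+a^5 .
$$

*Proof.* By (6), $\|u\|_{H^s}\lesssim_sM^{s/2}$. Let $P_{\le M}=\mathbf 1_{|D|\le M}$ and $\tilde u=P_{\le M}u$. Choosing $s>20\nu+8$ gives

$$\|u-\tilde u\|_{H^4}\le C_sM^{4-s/2}\le a^{10}$$

for large $M$. Since $\|\mathcal H''\|\le2$, we also have $\|\nabla\mathcal H(u)-\nabla\mathcal H(\tilde u)\|_2\le2a^{10}$. Hence (3) gives

$$
(\partial_t+i\Lambda)\tilde u=-i\Lambda P_{\le M}\mathcal N_2(\tilde u)+E,\qquad\|E\|_X\preceq a^2\|\tilde u\|_X+a^6 .
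$$

The three terms in (4) have phases $\Omega=\Phi$, $\Omega=-\Phi$, and $\Omega=\Lambda(\xi)+\Lambda(\zeta)+\Lambda(\xi+\zeta)$. By (2), $|h/\Omega|\lesssim M$ outside $\mathcal R$ for the frequencies that occur, and $|h_0/\Omega|\lesssim1$ everywhere.

Let $B$ be the quadratic map obtained from the part of $\Lambda P_{\le M}\mathcal N_2$ omitted in $Q$ by dividing each symbol by its phase. Its symbol is $O(M^{5/2})$. Put $z=\tilde u+B(\tilde u,\tilde u)$. Then $\|z-\tilde u\|_X\preceq a\|\tilde u\|_X$, and

$$
(\partial_t+i\Lambda)z=Q(\tilde u,\tilde u)+E+2B\big(\tilde u,(\partial_t+i\Lambda)\tilde u\big).
$$

The last term and $Q(z,z)-Q(\tilde u,\tilde u)$ are both $\preceq a^2\|\tilde u\|_X+a^5$ in $X$. The stated bounds follow. ∎

Suppose that (B) holds initially with an extra factor $\frac12$, and that (B) on any $[0,T']$ implies the same improved bound there. Then, by (L2) and continuity, the solution is smooth on $[0,1/a]$ and satisfies (B) throughout. We will use Proposition 8 in this way.

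### Wave packets

For a family of functions $\mathbf f=(f_\kappa)_{\kappa\in\Sigma}$ put

$$
\mathcal P\mathbf f=\sum_{\kappa\in\Sigma}\Lambda(\kappa)^{1/2}f_\kappa\,e^{i(\kappa x_1-\Lambda(\kappa)t)} .
$$

Call $\mathbf f$ *narrow* if its spectrum lies in $\{|\xi|\le a^{1/3}\}$.

**Lemma 9.** For narrow $\mathbf f,\mathbf g$ and $X\in\{A,L^2\}$,

$$
\|Q(\mathcal P\mathbf f,\mathcal P\mathbf g)-\mathcal P\Gamma(\mathbf f,\mathbf g)\|_X\preceq a^{1/3}\|\mathbf f\|_A\|\mathbf g\|_X .
$$

*Proof.* Each interaction involves $h_{\mathcal R}(\xi,\zeta)$ with $(\xi,\zeta)=(xe_1,ye_1)+O(a^{1/3})$, where two of $x,y,x+y$ belong to $\Sigma$. We claim that $(\xi,\zeta)\in\mathcal R$ exactly when $\{x,y\}=\{k_j,p_j\}$ for some $j<J$.

For these pairs $|\Phi(\xi,\zeta)|\preceq a^{1/3}$, so they lie in $\mathcal R$.

Conversely, let $(\xi,\zeta)\in\mathcal R$. By (13), $x$ and $y$ have the same sign, and so both are positive. Also $x,y\gtrsim1/M$ and $x+y>\frac12$. Perturbing the definition of $\mathcal R$ gives

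$$
|\Phi(x,y)|\le2M^{-1}\min(\Lambda(x),\Lambda(y)).\tag{15}
$$

Suppose first that one of $x,y$ is some $p_j$ with $j<J$, say $y=p_j$. Since $x+y>\frac12$, either $x=k_i$ or $x=k_i-p_j$. Thus $x-k_j$ equals $k_i-k_j$ or $k_i-k_{j+1}$. If this is nonzero, it has size at least $4/(9k_J)$. Then (8) gives $|\Phi(x,y)|\gtrsim k_J^{-5/2}\gtrsim M^{-1/8}$, contrary to (15). So $x=k_j$.

In the remaining case we may take $y=k_j$, with either $x=k_i$, or $x=k_i-k_j$ and $i\ge j+2$. Then $xy\ge k_j(p_j+p_{j+1})\ge\frac49\cdot\frac{17}9>\frac45$. By (7), $\Psi\ge\frac43$, which again contradicts (15). The claim follows.

On the pairs that remain, replace $\Lambda h$ by its value at the center, with an error $\preceq a^{1/3}$. The resonance relation and the definition of $\gamma_j$ then give exactly $\mathcal P\Gamma(\mathbf f,\mathbf g)$. ∎

For a function $g$, write $g_L(x)=g(x_1/L,x_2/\sqrt L)$, omitting $x_2$ if $d=1$. Then $\|g_L\|_A=\|g\|_A$ and $\|g_L\|_2=L^{(d+1)/4}\|g\|_2$.

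Suppose $g$ has spectrum in $\{|\xi|\le M\}$ and $L\ge1/a$. Then $g_L$ is narrow. On its spectrum $|\xi^\parallel|+|\xi^\perp|^2\preceq1/L$, and hence

$$
|\Lambda(\kappa e_1+\xi)-\Lambda(\kappa)|\preceq1/L\qquad(\kappa\in\Sigma).\tag{16}
$$

## 6. Proof of Theorem 1

Fix $\delta=1/50$ and $J=100N^2$, and let $\mathbf b$ be given by Lemma 7. We let $M\to\infty$. Constants $C_*$ may depend on $N$ and $\varepsilon$, but not on $M$.

**The approximate solution.** Fix $\chi\in C_c^\infty(\mathbb R^d;[0,1])$ equal to $1$ on the unit ball. Since $\Gamma$ is quadratic,

$$
\mathbf B(\tau,y)=\chi(y)\,\mathbf b(\tau\chi(y))
$$

solves $\partial_\tau\mathbf B=\Gamma(\mathbf B,\mathbf B)$ for $0\le\tau\le1$.

Let $\mathbf B^M$ be a smooth Fourier truncation of $\mathbf B$ to frequencies at most $M$. The truncation error and its $\tau$-derivative are smaller than every power of $1/M$ in $A\cap L^2$. Put

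$$
v(t)=a\,\mathcal P\big[\mathbf B^M(at,\cdot)_L\big],\qquad 0\le t\le T=1/a .
$$

For large $M$ the packets have disjoint spectra, so

$$
\|v(t)\|_2^2=a^2L^{(d+1)/2}\sum_\kappa\Lambda(\kappa)\|B^M_\kappa(at)\|_2^2.\tag{17}
$$

Choose $L$ so that $\|v(0)\|_2=\varepsilon$. Then $L\ge C_*^{-1}a^{-4/3}$, $\|v\|_{A^2}\le C_*a$ and $\|v\|_2\le C_*$.

On the spectra of $v$ and $Q(v,v)$ we have $|\xi^\perp|\preceq a^{2/3}$, so $W\le2$ there. By (16) and Lemma 9, the residual $E=(\partial_t+i\Lambda)v-Q(v,v)$ satisfies

$$
a^{-1}\|E\|_A+\|E\|_{L^2_W}\preceq a^{4/3}.
$$

Take $u(0)=v(0)$. Its spectrum lies near $k_0e_1$ and the points $p_je_1$, and $p_j\gtrsim1/N$. So $(\eta,\psi)(0)$ is Schwartz, and the support condition of the theorem holds.

**The error.** Assume (B) on $[0,T']$, and let $w=z-v$. Put

$$
\rho=a^{-1}\|\mathbf 1_{|D^\perp|\le1}w\|_A+\|w\|_{L^2_W}.
$$

By Cauchy–Schwarz, $\|\mathbf 1_{|D^\perp|>1}w\|_A\preceq a^{6/5}\|w\|_{L^2_W}$. Thus $\|w\|_A\le a\rho$.

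Proposition 8 gives $\rho(0)\preceq a$. As long as $\rho\le a^{1/4}$, it also gives

$$
(\partial_t+i\Lambda)w=2Q(v,w)+F,\qquad a^{-1}\|F\|_A+\|F\|_{L^2_W}\preceq a^{4/3}+a\rho^2\preceq a^{4/3}.
$$

We claim that the linear term loses no power of $M$:

$$
\|\mathbf 1_{|D^\perp|\le1}Q(v,w)\|_A\le C_*a\|w\|_A,\qquad |\langle W^2w,Q(v,w)\rangle|\le C_*a\|w\|_{L^2_W}^2.\tag{18}
$$

In $K_v$ the sum frequency $\xi+\zeta$ belongs to the spectrum of $v$. By (13) all frequencies are then at most $C_*$, and $W(\xi)\asymp W(\zeta)$. So this part satisfies both bounds.

In $S_v$ and $S_v^*$ we have $(\xi,\zeta)\in\mathcal R$ with $\zeta$ in the spectrum of $v$. By (12), $|\Lambda(\xi+\zeta)-\Lambda(\xi)|\le C_*$.

In the first bound of (18) only $|\xi^\perp|\le2$ occurs. In that strip $|\Lambda(\xi+\zeta)-\Lambda(\xi)|\to\infty$ as $|\xi|\to\infty$, uniformly in $\zeta$, because $\zeta^\parallel\gtrsim1/N$. So again all frequencies are at most $C_*$, and the bound follows.

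For the second bound, use (14) with $m=W^2$. We have

$$|W(\xi+\zeta)/W(\xi)-1|\lesssim a^{-3/5}|\zeta^\perp|\preceq a^{1/15}.$$

Since $\Lambda\lesssim M^{3/2}$ on $\mathcal R$, it follows that

$$
|(W^2\Lambda)(\xi+\zeta)-(W^2\Lambda)(\xi)|\le C_*W(\xi)W(\xi+\zeta).
$$

Young's inequality completes the proof of (18).

Now use Duhamel's formula for the first part of $\rho$ and the energy identity for the second. For $t\le1/a$ this yields

$$\rho(t)\le C_*a\int_0^t\rho+M^Ca^{1/3}.$$

Therefore $\rho\preceq a^{1/3}$. By continuity, the assumption $\rho\le a^{1/4}$ holds on all of $[0,T']$. It follows that $\|u-v\|_{A^2}\preceq a^{4/3}$, which improves (B). The solution is thus smooth on $[0,T]$, and $\|u(T)-v(T)\|_2\to0$ as $M\to\infty$.

**Conclusion.** If $j+1>(J+1)/40$, then $k_j^2>2N^2$. On the unit ball $\mathbf B(1,\cdot)=\mathbf b(1)$. So (17) and Lemma 7 give $\|\mathbf 1_{|D|\ge N}v(T)\|_2\ge2c_0\varepsilon$ for an absolute constant $c_0$ and all large $M$. This proves Theorem 1. ∎

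## 7. Proof of Theorem 2

The length of the ladder will now be a power of $T$, so we cannot afford the Gronwall constant of Section 6. We make the short wave much weaker than the long waves, and use an exact conservation law for the linearized resonant equation.

Let $\delta=\min(\theta/6,1/50)$, $a=1/T$, $M=T^{1/\nu}$ and $J=\lfloor M^{1/10}\rfloor$. Set

$$
\omega_j=\frac\pi2\sqrt{(j+1)(J-j)},\qquad q_j=\frac{\omega_j}{\gamma_j},\qquad r_j(\tau)=\binom Jj^{1/2}\sin^j\frac{\pi\tau}2\,\cos^{J-j}\frac{\pi\tau}2 .
$$

Direct differentiation shows that $r_j$ solves the first equation of (10) with these constant $\omega_j$. Also $\sum r_j^2=1$, $r_j(0)=\delta_{j0}$ and $r_j(1)=\delta_{jJ}$.

**The data.** Fix a Schwartz function $\chi$ with $\chi(0)=1$ and spectrum in the unit ball. Let

$$
L=a^{-1-3\delta},\qquad L'=a^{-1-\delta},\qquad\alpha=a^{11/10},\qquad\phi=\chi_{L'}/\|\chi_{L'}\|_2 .
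$$

Define $\mathbf f$ and $\mathbf g$ by $f_{p_j}=iaq_j\chi_L$ and $g_{k_j}=\alpha r_j(at)\phi$, with all other components zero. Put

$$
v(t)=e^{-it\Lambda}\big(\mathcal P\mathbf f|_{t=0}\big),\qquad w=\mathcal P\mathbf g,\qquad u(0)=v(0)+w(0).
$$

Since $q_j\lesssim J$, we have $\|v\|_{A^2}\lesssim aJ^2\le aM^{1/5}$. Also $\|v\|_2\preceq aL^{3/4}$, so $\|v\|_2\le a^{1/5}$. Finally $\|w\|_2\preceq\alpha$.

On the spectrum of $u(0)$, the multipliers $\langle\xi\rangle^{-1}$ and $|\xi|^{-1/2}$ and their gradients are $\preceq1$. Therefore

$$
\|\langle x\rangle^\beta(\eta,\psi)(0)\|_2\preceq aL^{\beta+(d+1)/4}
$$

for $\beta=0,1$, and by Hölder's inequality for all $\beta\in[0,1]$. Since $\beta_d=1-(d+1)/4$, this norm is at most $T^{\beta-\beta_d+6\delta}$, as required.

**The error.** The spectrum of $v$ lies in $\{|\xi|\le\frac3{10}\}$. By (13), $Q(v,v)=0$ and $K_v=0$.

By (16), $v=\mathcal P\tilde{\mathbf f}$, where $\tilde{\mathbf f}$ is narrow and $\|\tilde{\mathbf f}-\mathbf f\|_A\preceq a^{1+3\delta}$ on $[0,T]$. Moreover $\|(\chi_L-1)\phi\|_2\lesssim(L'/L)^{1/2}=a^\delta$. Lemma 9, (16) and the equation for $r_j$ now give

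$$
\|(\partial_t+i\Lambda)w-2Q(v,w)\|_2\preceq\alpha a^{1+\delta}.
$$

Assume (B) on $[0,T']$, and let $e=z-v-w$. Then $\|e(0)\|_2\preceq a^{6/5}\le\alpha a^\delta$. Functions with spectrum in $\{|\xi|\le M\}$ satisfy $\|\cdot\|_A\preceq\|\cdot\|_2$. So, as long as $\|e\|_2\le\alpha$,

$$
(\partial_t+i\Lambda)e=2Q(v,e)+F,\qquad\|F\|_2\preceq\alpha a^{1+\delta}+\alpha^2+a^{11/5}\preceq\alpha a^{1+\delta}.
$$

Take $m=1/\max(\Lambda,M^{-1})$. By (13), $m\Lambda=1$ at every frequency that occurs in $\mathcal R$. The commutator in (14) therefore vanishes, and

$$
\frac d{dt}\langle me,e\rangle=2\langle me,F\rangle .
$$

This is conservation of wave action. Since $M^{-2}\le m\le M$ on the spectrum of $e$, we obtain $\|e\|_2\preceq\alpha a^\delta$. By continuity this bound holds on all of $[0,T']$.

It follows that $\|u-v\|_{A^2}\preceq\alpha$, which improves (B). The solution is thus smooth on $[0,T]$, and

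$$
\|u(T)-v(T)-w(T)\|_2=o(\alpha).
$$

**The pointwise bound.** Let $\varphi=e^{ik_Jx_1}\phi$. Up to a unimodular constant, $w(T)=\alpha\Lambda(k_J)^{1/2}\varphi$. The spectra of $v$, $\bar v$ and $\bar w$ are disjoint from that of $\varphi$. Since $\langle D\rangle\eta=\operatorname{Re}u$, for large $T$ and every integer $m\ge1$ we have

$$
\alpha\le\Big|\int\langle D\rangle\eta(T)\,\bar\varphi\Big|\le\|\partial_{x_1}^m\eta(T)\|_\infty\,\|D_1^{-m}\langle D\rangle\varphi\|_{L^1}.
$$

The spectrum of $\varphi$ lies within distance $1$ of $k_Je_1$. By Bernstein's inequality, the last norm is at most

$$C_mk_J^{1-m}\|\phi\|_{L^1}\le C_mk_J^{1-m}a^{-4/5}.$$

Since $k_J\asymp T^{1/(20\nu)}$, the theorem follows with $c_\theta=1/(20\nu)$. ∎

## 8. Proof of Theorem 3

For part 2, apply Theorem 2 with $\theta/10$ in place of $\theta$ and with $T=\varepsilon^{-2-\theta}$. The data satisfy $\|u(0)\|_{H^s}\le C_s\varepsilon^{1+\theta/5}\le\varepsilon$. Choose $m$ with $c_{\theta/10}\,m\ge3$. For $s\ge m$, Sobolev embedding gives $\|u(T)\|_{H^s}\gtrsim T\gg1/\varepsilon$.

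For part 1, let $\mu$ range over $1,2,4,\dots$, and let $P_\mu$ be the projection onto $\mu\le\langle\xi\rangle<2\mu$. Fix $\vartheta=\frac12+\frac\theta8$. For an interval $I$ and $g:I\to L^2$, put

$$
\|g\|_I=\sup_I\|g\|_2+|I|^\vartheta\sup_{t\ne t'}\frac{\|g(t)-g(t')\|_2}{|t-t'|^\vartheta}.
$$

**Lemma 10.** Let $d=1$, and let $\mathcal T$ be a trilinear form with symbol bounded by $1$. If $g_i=P_{\mu_i}g_i$ and $\mu=\max\mu_i$, then

$$
\Big|\int_I\mathcal T\big(e^{-it\Lambda}g_1,e^{-it\Lambda}g_2,e^{-it\Lambda}g_3\big)dt\Big|\lesssim_\theta|I|^{1/2}\mu^{-1/4}\prod_i\|g_i\|_I .
$$

*Proof.* First suppose that the $g_i$ do not depend on $t$. The three frequencies have moduli $y\le x\le x+y$, with $\langle x\rangle\asymp\mu$. Up to sign, the phase is $\Omega=\Lambda(x+y)\pm\Lambda(x)\pm\Lambda(y)$. We claim that

$$
\big|\{y\in(0,x]:|\Omega|\le\lambda\}\big|\lesssim\lambda\langle x\rangle^{-1/2}\qquad(\lambda>0).\tag{19}
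$$

This is clear on any region where $|\Omega|\gtrsim y\langle x\rangle^{1/2}$. That lower bound holds in each of the following cases.

- If $\Omega\ne\Phi$, then $|\Omega|\ge\Lambda(x+y)-\Lambda(x)$, and $\Lambda'(r)\gtrsim\langle r\rangle^{1/2}$.
- If $\Omega=\Phi$ and $xy\le\frac19$, then (7) gives $|\Phi|\gtrsim y^{1/2}$, and $y\langle x\rangle\le1$.
- If $\Omega=\Phi$ and $xy\ge2$, then $\Psi\ge2$. So $|\Phi|\gtrsim\Lambda(y)\Psi\gtrsim x^2y/\Lambda(x)$, and $x\ge1$.

There remains $\Omega=\Phi$ on the interval $\frac19\le xy\le2$, where $x\ge\frac13$. There

$$
y\,\partial_y\log\Psi=\frac12+\frac y{x+y}-\frac{y^2}{1+y^2}\ge\frac12+\frac{y^2}{2+y^2}-\frac{y^2}{1+y^2}\ge\frac16 .
$$

So $\partial_y\Psi\gtrsim x$, while (7) gives $|\Phi|\gtrsim x^{-1/2}|\Psi-1|$. This proves (19).

Let $K=|\int_Ie^{it\Omega}dt|\le\min(|I|,2/|\Omega|)$. By (19), $\int_0^xK^2dy\lesssim|I|\langle x\rangle^{-1/2}$. Cauchy–Schwarz gives

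$$
\iint K\,|F_1(x+y)F_2(x)F_3(y)|\,dx\,dy\le\|KF_2\|_{L^2_{x,y}}\|F_1\|_2\|F_3\|_2 ,
$$

which proves the lemma for constant $g_i$.

In general, cut $I$ into $2^n$ equal intervals and freeze the $g_i$ at their left endpoints. Let $\mathcal S_n$ be the resulting integral. The constant case bounds $\mathcal S_0$, and it gives

$$
|\mathcal S_{n+1}-\mathcal S_n|\lesssim2^n(2^{-n}|I|)^{1/2}\,2^{-n\vartheta}\mu^{-1/4}\prod_i\|g_i\|_I .
$$

This is summable because $\vartheta>\frac12$. Finally, $\mathcal S_n$ converges to the original integral. ∎

Let $T=\varepsilon^{-2+\theta}$, $T_\mu=T\mu^{-3/2}$ and $f_\mu=P_\mu e^{it\Lambda}u$. Let $C_1=C_1(s)$ be large. On $[0,T']\subset[0,T]$ assume that, for all $\mu,t,t'$,

$$
\|u(t)\|_{H^s}\le C_1\varepsilon,\qquad \Delta:=\mu^s\|f_\mu(t)-f_\mu(t')\|_2\le4C_1\varepsilon\,\tau^\vartheta,\quad\text{where }\tau=\frac{|t-t'|}{T_\mu}.\tag{20}
$$

For a smooth solution the best constants in (20) depend continuously on $T'$, and the second vanishes at $T'=0$. Since $H^s\subset A^2$, by (L2) it suffices to improve both bounds. Note that (20) gives $\|f_\mu\|_I\lesssim\varepsilon\mu^{-s}$ whenever $|I|\le T_\mu$.

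**The increments.** If $\tau\ge1$, the first bound in (20) already improves the second. So let $\tau\le1$ and $I=[t,t']$. By (3),

$$
\Delta\lesssim\varepsilon^2\mu^{3/2}|I|=\varepsilon^2T\tau\le\tau.\tag{21}
$$

In the same way, the terms $\mathcal N_n$ with $n\ge3$ contribute $O(\varepsilon^3T\tau)=O(\varepsilon^{1+\theta}\tau)$ to $\Delta$.

For $\mathcal N_2$, consider input frequencies $\mu'\ge\mu''$, where necessarily $\mu'\gtrsim\mu$. By (2), the symbol of $\Lambda\mathcal N_2$ is $O(\mu^{3/2}(\mu''/\mu')^{1/2})$. Cut $I$ into $O((\mu'/\mu)^{3/2})$ equal intervals of length at most $T_{\mu'}$. On each of them apply Lemma 10, by duality. The contribution to $\Delta$ is bounded by a constant times

$$
\mu^{s+\frac32}\Big(\frac{\mu''}{\mu'}\Big)^{\frac12}(\mu')^{-\frac14}\Big(\frac{\mu'}\mu\Big)^{\frac34}|I|^{\frac12}\frac{\varepsilon^2}{(\mu'\mu'')^s}
=\varepsilon^2(T\tau)^{\frac12}\Big(\frac\mu{\mu'}\Big)^s(\mu'')^{\frac12-s}.
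$$

Summing gives $\Delta\lesssim\varepsilon^{1+\theta/2}\tau^{1/2}$. Take the geometric mean of this bound and (21), with weights $1-\theta/4$ and $\theta/4$. We get $\Delta\lesssim\varepsilon^{1+\theta/8}\tau^\vartheta$, which improves the second bound in (20).

**The energy.** Integrate (5) in time. The error term contributes $O(\varepsilon^4T)$. So does the part of $\mathcal C$ with $\mu_1>\varepsilon^{-2}$, since $\mu_1^{-1/2}\le\varepsilon$ there.

Consider a dyadic piece of $\mathcal C$ with $\mu_3\le\mu_2\asymp\mu_1\lesssim\varepsilon^{-2}$. Cut the time interval into $O(\mu_1^{3/2})$ intervals of length at most $T_{\mu_1}$. Lemma 10 bounds the piece by a constant times

$$
(\mu_1^{3/2}T)^{1/2}\mu_1^{-1/4}\cdot\mu_1^{2s-1/2}\mu_3^2\cdot\varepsilon^3\mu_1^{-2s}\mu_3^{-s}=\varepsilon^3T^{1/2}\mu_3^{2-s}.
$$

Hence $|\mathcal E(t)-\mathcal E(0)|\lesssim\varepsilon^{2+\theta/2}\log(1/\varepsilon)$. Since $\mathcal E\asymp\|u\|_{H^s}^2$, this improves the first bound in (20). ∎

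## 9. Proof of Theorem 4

For $n\in\mathbb N$, let $F_n$ be the set of data in $\mathcal Y$ that have a global solution $U=(\eta,\psi)$, weakly continuous in $\mathcal X^s$, with

$$\|U(t)\|_{\mathcal X^s}\le n(1+t)^\varrho\qquad(t\ge0).$$

By (1) and (L1), such solutions are locally Lipschitz in time with values in $L^2$, with uniform constants. By interpolation they are continuous in $\mathcal X^{s'}$ for $s'<s$. So they are unique, by (L1).

**Each $F_n$ is sequentially weakly closed.** Let $U^l(0)\in F_n$ converge weakly. By Arzelà–Ascoli, a subsequence of $U^l(t)$ converges for every $t$, weakly in $\mathcal X^s$ and strongly in $C^2_{\rm loc}$. The limit $U$ is weakly continuous and obeys the same bound. To see that it solves (1), we need only pass to the limit in $G(\eta^l)\psi^l$.

Use the notation of the proof of Lemma 5. The flattened gradients $Y^l=\nabla_{x,z}\phi^l$ are bounded in $L^2$. They are characterized by

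$$Y^l-F^l\in\operatorname{Ran}\Pi,\qquad \Pi(I+\mathsf M^l)Y^l=0.$$

No smallness is needed here, because the matrices $I+\mathsf M^l$ are uniformly positive definite. We have $F^l\rightharpoonup F$, and $\mathsf M^l\to\mathsf M$ boundedly and pointwise. Hence $Y^l$ converges weakly to the flattened gradient associated with $U$.

For a test function $\varphi$,

$$
\int\varphi\,G(\eta^l)\psi^l=\big\langle(I+\mathsf M^l)Y^l,\nabla_{x,z}e^{z|D|}\varphi\big\rangle\longrightarrow\int\varphi\,G(\eta)\psi .
$$

The $H^{s-1}$ bound in (L1) upgrades this to locally uniform convergence. So $U$ solves (1), and $U(0)\in F_n$.

**Each $F_n$ has empty interior.** We first show that for every $r>0$ there is a smooth solution $V$ on some interval $[0,T]$ with

$$
V(0)\in\mathcal Y,\qquad\|V(0)\|_{\mathcal X^s}<r,\qquad\|V(T)\|_{\mathcal X^s}>n(1+T)^\varrho.\tag{22}
$$

For $\varrho=0$, apply Theorem 1 with $\varepsilon=1/N$ and $N$ large. The support condition gives $\|V(0)\|_{\mathcal X^s}\lesssim N^{-1/2}$, while $\|V(T)\|_{\mathcal X^s}\gtrsim N^{s-3/2}$.

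For $\varrho>0$, apply Theorem 2 with $\theta=\frac18$ and $m=\lfloor s\rfloor-1$, and write $c=c_{1/8}$. The data tend to zero as $T\to\infty$, while $\|V(T)\|_{\mathcal X^s}\gtrsim T^{c(s-2)-2}$. This gives (22) with $\varrho=cs/2$, provided $s>4+4/c$.

Now suppose that $F_n$ contains the ball of radius $r$ about some $U_0$. Then $U_0+V(0)(\cdot-le_1)\in F_n$ for every $l$. By translation invariance,

$$U_0(\cdot+le_1)+V(0)\in F_n.$$

As $l\to\infty$ these data converge weakly to $V(0)$, so $V(0)\in F_n$. By uniqueness this contradicts (22).

The sets $F_n$ are therefore closed and nowhere dense. By Baire's theorem, $\mathcal Y\setminus\bigcup_nF_n$ is a dense $G_\delta$ set. Every datum in it satisfies one of the two alternatives of the theorem. ∎
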